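\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Completion by extension]{Completion by extension under a scalar curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the shielding principle for positive scalar curvature, we prove Gromov's completion by extension conjecture in all dimensions. Let $X^n$ be a possibly incomplete Riemannian manifold with scalar curvature at least $\sigma$, and let $0\leq\sigma_-<\sigma$. We show that the part of $X$ at distance more than $r$ from its ideal boundary embeds isometrically in a complete manifold with scalar curvature greater than $\sigma_-$, provided that $r>2\pi\sqrt{(n-1)/(n(\sigma-\sigma_-))}$. This part may be {\it non-compact}, and no spin or bounded geometry condition is needed. The complete manifold is an open subset of $X$ with a new metric, and for such extensions the constant is optimal.
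\end{abstract}

\maketitle

\section{Introduction}

A basic problem in scalar curvature geometry is to decide which Riemannian manifolds occur as pieces of complete manifolds with a given lower curvature bound. Without a curvature condition, every complete manifold with boundary has a complete extension, by the work of Pigola-Veronelli \cite{PV}. With a lower bound on the scalar curvature there are obstructions, as the fill-in theorems of Shi-Wang-Wei \cite{SWW} and Miao \cite{Miao} show. We refer to \cite{BH,WWZ} for related deformation and extension results on manifolds with boundary.

In recent years it has become clear that the geometry far behind a region of positive scalar curvature has little influence. This shielding principle comes from Gromov's $\mu$-bubbles \cite{Gromov2018,Gromov2023} and the work of Lesourd-Unger-Yau \cite{LUY}. Chu-Lee-Zhu \cite{CLZ} used a quantitative form of it to cut away singular arbitrary ends at a well chosen position, and used a warping factor to preserve the shielding condition under a local change of metric. Shielding also enters the dimension descent arguments of Brendle-Wang \cite{BW} and Bi-Zhu \cite{BZ}.

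In those works shielding serves to prove obstructions. Here we use it to construct metrics, and we ask whether the part behind the shield can be {\it replaced} by something complete. We begin with a definition. All manifolds are smooth and have no boundary unless stated otherwise.

\begin{defn}
For a Riemannian manifold $(X,g)$ and $r>0$, let $X_{-r}$ be the set of points $x\in X$ such that the closed ball $\bar B(x,r)$ is compact.
\end{defn}

If $X$ is the interior of a compact manifold with boundary, then $X_{-r}$ is what remains after removing the closed $r$-neighborhood of the boundary. In general $X_{-r}$ need not be relatively compact. Gromov \cite{Gromov2017} proposed the following conjecture, which we paraphrase in our notation.

\begin{conj}[Completion by extension]\label{Conj}
There is a constant $C_n$ with the following property. If $R(g)\geq\sigma>\sigma_->0$ on $X^n$ and $r\geq C_n(\sigma-\sigma_-)^{-1/2}$, then $X_{-r}$ embeds isometrically in a complete $n$-manifold with scalar curvature at least $\sigma_-$.
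\end{conj}

For $n=2$ this follows from the Bonnet-Myers argument. Our main result confirms it in all other dimensions.

\begin{thm}\label{intro-main}
Let $n\geq3$, $0\leq\sigma_-<\sigma$ and
\begin{equation}\label{Eq: L}
r>L:=2\pi\sqrt{\frac{n-1}{n(\sigma-\sigma_-)}}.
\end{equation}
Let $(X^n,g)$ be a Riemannian manifold and $K$ any subset of $X_{-r}$. Assume that $R(g)\geq\sigma$ on the $r$-neighborhood $N_r(K)$. Then there are an open set $\Omega$ with $K\subset\Omega\subset N_r(K)$ and a smooth complete metric $g'$ on $\Omega$ such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $g'=g$ in a neighborhood of $K$;
\item[(ii)] $\inf_\Omega R(g')>\sigma_-$.
\end{enumerate}
\end{thm}

Since $\Omega\subset X$, the extension inherits any orientation, spin structure or map to a classifying space that $X$ has. Letting $\sigma_-\to0$ in the next result shows that the constant $2\pi\sqrt{(n-1)/n}$ in \eqref{Eq: L} cannot be lowered.

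\begin{thm}\label{intro-sharp}
Let $n\geq3$, $\sigma>0$ and $r<2\pi\sqrt{(n-1)/(n\sigma)}$. There are a Riemannian manifold $(X^n,g)$ with $R(g)\equiv\sigma$ and a compact set $K\subset X_{-r}$ such that no open subset of $X$ containing $K$ has a complete metric of uniformly positive scalar curvature.
\end{thm}

We make no claim about the best constant for extensions that are not subsets of $X$.

The closest earlier results we know are those of Wang-Zhu \cite{WZ} and Chen \cite{Chen}. In low dimensions, they use $\mu$-bubbles and conformal deformations to produce new metrics of positive scalar curvature on compact domains of an exhaustion, and from these, complete metrics of uniformly positive scalar curvature on certain open manifolds. To our knowledge, no previous result in any dimension $n\geq3$ keeps both the given metric on $K$ and a definite lower bound. There are three difficulties. Firstly, $\mu$-bubbles may be singular when $n\geq8$. Secondly, without bounded geometry a conformal factor obtained from a linear equation is not under pointwise control, so the metric on $K$ and the constant $\sigma_-$ are both lost. Thirdly, a conformal factor which is at most one preserves a positive lower bound, but it may destroy completeness, especially along a non-compact cut.

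Our strategy follows the idea of \cite{CLZ}: a shielding function $h$ decides where to cut, and a weight carries the curvature bound through the change of metric. In place of a $\mu$-bubble we use a solution of
\begin{equation}\label{Eq: main}
\Div Z=-h-\frac{\e}{u-f},\qquad Z=z\,\frac{\nabla u}{|\nabla u|},
\end{equation}
where $f$ is a Lipschitz exhaustion function and $z\in[0,1)$ increases with $|\nabla u|$. The solution blows up inside the shield, and $\Omega$ is the set where it is finite. We then stretch the metric along $\nabla u$ and shrink it along the level sets of $u$, using the weight $\sqrt{1-z^2}$.

For $z=|\nabla u|/\sqrt{1+|\nabla u|^2}$ this is a conformal change of the metric on the graph of $u$. The curvature formula is then the one of Schoen-Yau \cite{SY}, who also introduced blow-up along cylinders in their study of Jang's equation. Bray-Khuri \cite{BK} generalized that formula to warped graphs, and graph deformations were recently used in all dimensions in \cite{WangZhang,OA1}. What we add is a different choice of $z$. It tends to one so fast that $u$ is Lipschitz for the new metric, which gives completeness. It almost vanishes for $|\nabla u|\leq1$, which lets $u$ follow $f$ along a non-compact $K$ while the metric there barely changes. No regularity theory for minimal hypersurfaces is used.

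\medskip

The paper is arranged as follows. Section 2 contains the deformation and two estimates for the operator in \eqref{Eq: main}. In Section 3 we solve the equation and prove Theorem \ref{intro-main}. In Section 4 we prove Theorem \ref{intro-sharp} and give two applications.

\section{A deformation along level sets}

In this section $(M^n,g)$ is a Riemannian manifold with $n\geq3$, and $C$ denotes constants depending only on $n$. We put
\[
c=\frac n{n-1},\qquad \gamma=\frac{n-2}{n-1}.
\]
For a smooth function $u$ let $p=|\nabla u|$. Where $p>0$ we write $\nu=\nabla u/p$ and $\ell=\log p$. We denote by $A$ and $H=\Div\nu$ the second fundamental form and the mean curvature of the level sets $\Sigma$, and by $D$ the gradient along $\Sigma$. A subscript $\nu$ means differentiation by the vector field $\nu$. We recall the standard formulas
\begin{equation}\label{Eq: variation}
\nabla_\nu\nu=D\ell,\qquad H_\nu=\Delta_\Sigma\ell-|D\ell|^2-|A|^2-\Ric(\nu,\nu).
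\end{equation}

Given a vector field $Z$ with $|Z|<1$, identified with its dual form, we define
\begin{equation}\label{Eq: metric}
\Theta=\sqrt{1-|Z|^2},\qquad \hat g=\Theta^{\frac2{n-1}}\left(g+\Theta^{-2}Z\otimes Z\right),\qquad F=\Div Z.
\end{equation}
We start with a formula for $R(\hat g)$. The change of lapse in its proof is the one used for quasi-spherical metrics by Bartnik \cite{Bartnik}.

\begin{lma}\label{Lem: identity}
Suppose that $p>0$ and $Z=z\nu$ for a smooth function $z$ with values in $(0,1)$. Put $m=-\log\Theta$. Then
\begin{equation}\label{Eq: identity}
\begin{split}
\Theta^{\frac2{n-1}}R(\hat g)={}&R(g)+2\langle Z,\nabla F\rangle+F^2+z^2|A|^2+z_\nu^2+(2-\gamma)\Theta^2m_\nu^2\\
&+2\langle Dm,D\ell\rangle-\gamma|Dm|^2.
\end{split}
\end{equation}
\end{lma}

\begin{proof}
Locally $g=N^2du^2+g_u$ with $N=e^{-\ell}$, and
\[
R(g)=R_\Sigma-2N^{-1}\Delta_\Sigma N-2H_\nu-H^2-|A|^2.
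\]
The metric $\tilde g=g+\Theta^{-2}Z\otimes Z$ has the same form, with $N,\nu,A$ replaced by $e^mN,\Theta\nu,\Theta A$. Hence
\[
R(\tilde g)=R(g)+z^2(2H_\nu+H^2+|A|^2)+2\Theta^2m_\nu H-2\Delta_\Sigma m-2|Dm|^2+4\langle Dm,D\ell\rangle.
\]
We also have $|dm|^2_{\tilde g}=|Dm|^2+\Theta^2m_\nu^2$ and
\[
\Delta_{\tilde g}m=\Delta_\Sigma m+\langle Dm-D\ell,Dm\rangle+\Theta^2(m_{\nu\nu}+Hm_\nu-m_\nu^2).
\]
Since $\hat g=e^{-2m/(n-1)}\tilde g$, the left side of \eqref{Eq: identity} is $R(\tilde g)+2\Delta_{\tilde g}m-\gamma|dm|_{\tilde g}^2$, which equals
\[
\begin{split}
R(g)&+z^2(2H_\nu+H^2+|A|^2)+\Theta^2\left(4Hm_\nu+2m_{\nu\nu}-(2+\gamma)m_\nu^2\right)\\
&+2\langle Dm,D\ell\rangle-\gamma|Dm|^2.
\end{split}
\]
On the other hand, $F=zH+z_\nu$, $zz_\nu=\Theta^2m_\nu$ and $zz_{\nu\nu}=\Theta^2(m_{\nu\nu}-2m_\nu^2)-z_\nu^2$. These give
\[
2zF_\nu+F^2=z^2(2H_\nu+H^2)+\Theta^2\left(4Hm_\nu+2m_{\nu\nu}-4m_\nu^2\right)-z_\nu^2.
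\]
Comparing the last two displays proves the lemma.
\end{proof}

Next we choose $z$. For a function $z(p)$ with values in $[0,1)$, let
\[
\theta=\frac{pzz_p}{1-z^2}=-\frac{\partial\log\sqrt{1-z^2}}{\partial\log p}.
\]
Fix a smooth function $z_0:[0,\infty)\to[0,1)$ with $z_0=0$ on $[0,1]$ and $z_0'>0$ on $(1,\infty)$, such that its $\theta$ is at most $1$ on $[0,3]$, at most $2$ everywhere, and equal to $2$ on $[5,\infty)$. Such a function is obtained by taking $z_0$ small on $[0,4]$ and then prescribing $\theta$. Fix also a smooth $z_1\geq0$ with $z_1(p)=p$ on $[0,2]$ and $z_1=0$ on $[3,\infty)$.

\begin{defn}
Given a smooth function $\lambda:M\to(0,\lambda_*]$, we set
\[
z=z_0(p)+\lambda z_1(p),\qquad Z[u]=z\,\frac{\nabla u}{p}.
\]
\end{defn}

Note that $Z[u]=\lambda\nabla u$ where $p\leq1$, so $Z[u]$ is smooth. We fix $\lambda_*\in(0,1)$ so small that $z<1$, $z_p\geq 1/C$ on $[2,3]$, and $0<\theta\leq2$ for $p>0$. Then $z_p>0$ everywhere, so the operator $u\mapsto\Div Z[u]$ is elliptic. For $p\geq5$ the function $1-z^2$ is a constant multiple of $p^{-4}$. Therefore
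\begin{equation}\label{Eq: z}
z\leq Cp,\quad \lambda z_1^2\leq Cz,\quad \Theta\leq C(1+p)^{-2},\quad z_p+p|z_{pp}|\leq C(1+p)^{-5}.
\end{equation}
Moreover,
\begin{equation}\label{Eq: Glaeser}
z_p^2\leq Cz\,(1+p)^{-10}\quad\text{for }p\geq\tfrac12.
\end{equation}
Indeed, $(z_0')^2\leq2z_0\sup|z_0''|$ because $z_0\geq0$, and $z\geq\lambda/C$ for $p\geq\frac12$.

The main result of this section is the following.

\begin{prop}\label{Prop: deformation}
For any smooth $u$, the metric \eqref{Eq: metric} associated with $Z=Z[u]$ satisfies $|du|_{\hat g}\leq C$ and
\begin{equation}\label{Eq: curvature}
\Theta^{\frac2{n-1}}R(\hat g)\geq R(g)+czF^2+2\langle Z,\nabla F\rangle-C\frac{|\nabla\lambda|^2}{\lambda}.
\end{equation}
\end{prop}

\begin{proof}
We have $|du|_{\hat g}=p\Theta^\gamma$, which is bounded by \eqref{Eq: z} since $2\gamma\geq1$. In the interior of $\{p=0\}$ we have $\hat g=g$ and \eqref{Eq: curvature} is trivial. By continuity it suffices to consider points with $p>0$.

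Since $2-\gamma\geq1$ and $\Theta^2m_\nu=zz_\nu$, the Cauchy-Schwarz inequality gives
\[
z^2|A|^2+z_\nu^2+(2-\gamma)\Theta^2m_\nu^2\geq\frac{(F-z_\nu)^2}{n-1}+\frac{z_\nu^2}{\Theta^2}\geq\frac{F^2}{n-z^2}.
\]
The function $1+(n-z^2)^{-1}-cz$ is decreasing on $[0,1]$ and vanishes at $z=1$. This accounts for the term $czF^2$.

Next, $Dm=\theta D\ell+\xi$ with $\xi=\Theta^{-2}zz_1D\lambda$. Hence
\[
2\langle Dm,D\ell\rangle-\gamma|Dm|^2=\Big(\frac2\theta-\gamma\Big)|Dm|^2-\frac2\theta\langle Dm,\xi\rangle\geq-\frac{|\xi|^2}{\theta(2-\gamma\theta)}.
\]
Here $2-\gamma\theta\geq2/(n-1)$, and $\xi=0$ for $p\geq3$. For $p\leq3$ we have $\Theta\geq1/C$, $z_1\leq Cp$ and $z_p\geq\lambda/C$, so
\[
\frac{|\xi|^2}{\theta}=\frac{zz_1^2|D\lambda|^2}{\Theta^2pz_p}\leq C\frac{|\nabla\lambda|^2}{\lambda}.
\]
Now \eqref{Eq: curvature} follows from Lemma \ref{Lem: identity}.
\end{proof}

We will need a gradient estimate which is local both in $x$ and in $u$. Cutoff functions of this kind were used by Korevaar \cite{Korevaar} for the mean curvature operator.

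\begin{lma}\label{Lem: gradient}
Let $F=\Div Z[u]$. Suppose that $\ell-\vp-\psi(u)$ has a local maximum at a point where $p\geq\frac12$, where $\vp$ and $\psi$ are smooth. Then at this point
\[
F_\nu\leq C\left(|\Ric|+|\nabla^2\vp|+|\nabla\vp|^2+|\psi''|+|\psi'|^2+|\nabla^2\lambda|+\lambda^{-1}|\nabla\lambda|^2\right).
\]
\end{lma}

\begin{proof}
Denote the expression in parentheses by $Q$. At the maximum point we have $D\ell=D\vp$ and $\ell_\nu=\vp_\nu+\psi'p$. Restricting to the level set and to the integral curve of $\nu$, we get
\[
\Delta_\Sigma\ell\leq\tr_\Sigma\nabla^2\vp-H\vp_\nu,\qquad
\ell_{\nu\nu}\leq\nabla^2\vp(\nu,\nu)+|D\vp|^2+\psi''p^2+\psi'p\,\ell_\nu.
\]
In particular $\ell_\nu^2\leq Cp^2Q$ and $\ell_{\nu\nu}\leq Cp^2Q$. By \eqref{Eq: variation},
\[
\begin{split}
F_\nu=zH_\nu+z_\nu H+z_{\nu\nu}&\leq CQ+(z_\nu-z\vp_\nu)H-\frac{zH^2}{n-1}+z_{\nu\nu}\\
&\leq CQ+C\frac{z_\nu^2}{z}+z_{\nu\nu}.
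\end{split}
\]
Since $z_\nu=pz_p\ell_\nu+z_1\lambda_\nu$, the bounds \eqref{Eq: z} and \eqref{Eq: Glaeser} give $z_\nu^2\leq CzQ$. Finally,
\[
z_{\nu\nu}=pz_p\ell_{\nu\nu}+(pz_p+p^2z_{pp})\ell_\nu^2+2pz_1'\lambda_\nu\ell_\nu+z_1\left(\nabla^2\lambda(\nu,\nu)+\langle\nabla\lambda,D\vp\rangle\right).
\]
As $z_p>0$ and $z_1$ has compact support, \eqref{Eq: z} shows $z_{\nu\nu}\leq CQ$.
\end{proof}

The last lemma is the comparison with hemispheres of Concus-Finn \cite{CF}, adapted to our operator.

\begin{lma}\label{Lem: hemisphere}
Let $s\leq1$ be less than the injectivity radius at $x$, and suppose that $|\Rm|\leq s^{-2}$ and $|\nabla\lambda|\leq1$ on $B(x,s)$. If $u$ is smooth on $\bar B(x,s)$ and $F=\Div Z[u]$, then there are $y_\pm\in B(x,s)$ with
\[
u(y_+)\geq u(x),\quad F(y_+)\leq C/s,\qquad u(y_-)\leq u(x),\quad F(y_-)\geq-C/s.
\]
\end{lma}

\begin{proof}
Let $t=\dist(x,\cdot)$ and $b=-\sqrt{s^2-t^2}$. For this function $p=t/\sqrt{s^2-t^2}$, and
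\[
\Div Z[b]=z\Delta t+s^{-1}z_p(1+p^2)^{3/2}+z_1\langle\nabla\lambda,\nabla t\rangle.
\]
By \eqref{Eq: z} and $|\Delta t|\leq C/t$, we have $|\Div Z[b]|\leq C/s$. Since $b$ has infinite slope at $t=s$, the maximum of $u-b$ is attained at an interior point $y_+$. By ellipticity $F(y_+)\leq\Div Z[b](y_+)$, and $u(y_+)-u(x)\geq b(y_+)-b(x)\geq0$. To find $y_-$, apply this to $-u$.
\end{proof}

\section{Completion by extension}

In this section we prove Theorem \ref{intro-main}, whose hypotheses are assumed throughout. Put
\[
\delta=\frac{r-L}{10},\qquad d=\dist(\cdot,K).
\]
We can treat the components of $\{d<r-2\delta\}$ one at a time, because our constants will not depend on the component. Let $M$ be one of them.

Since $c(\sigma-\sigma_-)=(2\pi/L)^2$, we can fix $0<\kappa<\sigma-\sigma_-$ and $\e>0$ such that
\begin{equation}\label{Eq: constants}
\sqrt{c'\kappa}>\frac{2\pi}{L+\delta},\qquad\text{where}\quad\frac1{c'}=\frac1c+\e.
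\end{equation}
From now on $C$, $C_0$ and $c_0$ denote positive constants depending only on $n$, $\kappa$ and $\e$. We will also use a small constant $\rho_0>0$, depending only on $n,\sigma,\sigma_-,r,\kappa,\e$, which is decreased finitely many times.

We first construct the data of \eqref{Eq: main}. Fix a smooth function $\zeta_0:M\to[0,1]$ which equals one on $\{d\leq\delta/2\}$ and vanishes on $\{d\geq\delta\}$. The function $\rho$ below is a local length scale, and it replaces any assumption of bounded geometry.

\begin{prop}[Shielding data]\label{Prop: data}
There are smooth functions $f\geq0$, $\rho>0$ and $h$ on $M$ such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $|\nabla f|\leq\frac12$, and $\{f\leq T\}\cap\{d\leq r-3\delta\}$ is compact for every $T$;
\item[(b)] $|\nabla^k\rho|\leq\rho_0$ for $0\leq k\leq4$, the ball $B(x,2\rho(x))$ is relatively compact in $M$, the injectivity radius at $x$ exceeds $2\rho(x)$, and
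\[
|\nabla^k\Rm|+|\nabla^kf|+|\nabla^k\zeta_0|\leq\rho^{-1}\quad\text{for }0\leq k\leq4;
\]
\item[(c)] $2|\nabla h|\leq\kappa+c'h^2$ and $|h|\leq C_0\rho^{-4}$;
\item[(d)] $h=-C_0\cot(\rho^4)$ on $\{d\leq4\delta\}$, and $h=C_0\cot(\rho^4)$ on $\{d\geq r-4\delta\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Every point of the closure $\bar M\subset X$ is the center of a compact ball of radius $\delta$. So the $\delta/2$-neighborhood of a compact subset of $\bar M$ is relatively compact in $X$. By induction on the radius, balls for the intrinsic distance of $M$ are relatively compact in $X$. Smoothing one quarter of the intrinsic distance to a point as in \cite{GW}, and adding a constant, gives $f$.

Condition (b) asks that $\rho$ and finitely many of its derivatives be smaller than a given positive continuous function. This is achieved by $\rho=\sum\e_i\phi_i$, where $\{\phi_i\}$ is a locally finite partition of unity with compact supports and the $\e_i>0$ are small.

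Since $r-8\delta=L+2\delta$, smoothing a function of $d$ gives a smooth $\chi:M\to[-1,1]$ with $\chi=-1$ on $\{d\leq4\delta\}$, $\chi=1$ on $\{d\geq r-4\delta\}$ and $|\nabla\chi|\leq2/(L+\delta)$. Define
\[
C_0=\sqrt{\kappa/c'},\qquad\vartheta=\chi\cdot\Big(\frac\pi2-\rho^4\Big),\qquad h=C_0\tan\vartheta.
\]
Then (d) and the bound on $|h|$ are clear. Moreover
\[
2|\nabla h|=\frac{2|\nabla\vartheta|}{\sqrt{c'\kappa}}\,(\kappa+c'h^2),\qquad 2|\nabla\vartheta|\leq\frac{2\pi}{L+\delta}+8\rho_0,
\]
so (c) follows from \eqref{Eq: constants} when $\rho_0$ is small.
\end{proof}

We take $\rho_0<\delta/10$. By (b), the values of $\rho$ on $B(x,2\rho(x))$ lie between $\rho(x)/2$ and $2\rho(x)$. We define $Z[u]$ using
\[
\lambda=\rho^{20}.
\]
Then $|\nabla^2\lambda|+\lambda^{-1}|\nabla\lambda|^2\leq C\rho^{18}$. The next proposition determines where the manifold is cut.

\begin{prop}[Blow-up solution]\label{Prop: solution}
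There are an open set $\Omega\subset M$ and a smooth proper function $u:\Omega\to(0,\infty)$ such that $v=u-f$ satisfies
\begin{equation}\label{Eq: PDE}
\Div Z[u]=-h-\frac\e v,\qquad v\geq c_0\rho^4.
\end{equation}
The set $\Omega$ contains $M\cap\{d\leq3\delta\}$, and $v\leq\rho^3$ there.
\end{prop}

\begin{proof}
We divide the proof into three steps.

\medskip
\noindent{\bf Step 1.} {\it Approximate solutions.}
For integers $j\geq1$ and $t>f(x)$, let
\[
F_j(x,t)=-h(x)-\frac{\e}{t-f(x)}+\frac{t-f(x)}j.
\]
Put $c_0=\e/(C_0+3)$ and $\underline u=f+c_0\rho^4$. For small $\rho_0$ we have $|\nabla\underline u|\leq1$, so $Z[\underline u]=\lambda\nabla\underline u$ and $|\Div Z[\underline u]|\leq1$. We also have $F_j(\cdot,\underline u)\leq-2$ by (c). Thus
\[
E:=\Div Z[\underline u]-F_j(\cdot,\underline u)>0.
\]

Exhaust $M$ by compact smooth domains $M_j$, and embed $M_j$ in a closed $n$-manifold $Q_j$, for instance its double. Extend $g,f,\lambda,\underline u,h$ smoothly from $M_j$ to $Q_j$, keeping $0<\lambda\leq\lambda_*$ and $\underline u>f$. After increasing $h$ outside $M_j$, we still have $E>0$. On $Q_j$ consider the equations
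\begin{equation}\label{Eq: continuity}
\Div Z[u]=F_j(\cdot,u)+(1-\tau)E,\qquad u>f,\qquad\tau\in[0,1].
\end{equation}
For $\tau=0$ the function $\underline u$ is a solution. Since $\partial_tF_j\geq1/j$, the linearized operator is invertible, and the maximum principle gives $u\geq\underline u$. At a maximum point of $u-f$ we have $F_j(\cdot,u)\leq\Div Z[f]$, which bounds $u$ from above. At a maximum point of $p$, either $p<\frac12$ or Lemma \ref{Lem: gradient} applies with $\vp=\psi=0$. In the latter case it bounds
\[
\partial_tF_j\cdot(p-f_\nu)-h_\nu+(1-\tau)E_\nu
\]
from above, and hence bounds $p$. All these bounds are independent of $\tau$. The equation is therefore uniformly elliptic, and \cite[Theorem 13.1]{GT} and Schauder theory bound all derivatives. The continuity method gives a solution $u_j\geq\underline u$ of \eqref{Eq: continuity} with $\tau=1$. Write $v_j=u_j-f$.

\medskip
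\noindent{\bf Step 2.} {\it Passing to the limit.}
Fix $T>0$ and a smooth function $\zeta:M\to[0,1]$ with compact support, and let $j$ be large. Consider a positive maximum of $p\,\zeta^2(T-u_j)^2$ on $\{u_j<T\}$, and suppose that $p\geq1$ there. Since $v_j\leq u_j<T$, at this point
\[
(\Div Z[u_j])_\nu\geq\frac{\e p}{2T^2}-|\nabla h|.
\]
Lemma \ref{Lem: gradient} with $\vp=-2\log\zeta$ and $\psi(t)=-2\log(T-t)$ bounds the left side by $C'(\zeta^{-2}+(T-u_j)^{-2})$, with $C'$ independent of $j$. Hence $p\,\zeta^2(T-u_j)^2$ is bounded independently of $j$ on $\{u_j<T\}$.

As $T$ and $\zeta$ are arbitrary, for each $T$ the functions $\min\{u_j,T\}$ are uniformly Lipschitz on compact sets. A subsequence of $u_j$ thus converges to a continuous function $u:M\to(0,\infty]$, locally uniformly after each truncation. Let $\Omega=\{u<\infty\}$. On compact subsets of $\Omega$ we have bounds for $u_j$, $|\nabla u_j|$ and $1/v_j$. The interior estimates quoted above then give smooth convergence on $\Omega$, and \eqref{Eq: PDE} follows.

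\medskip
\noindent{\bf Step 3.} {\it Location of $\Omega$.}
We apply Lemma \ref{Lem: hemisphere} to $u_j$ at a point $x\in M$, with $s=\rho(x)^3$ and $j$ large.

Suppose that $d(x)\leq3\delta$. By (d) we have $-h\geq\rho(x)^{-4}/C$ on $B(x,s)$. Therefore
\[
\frac{\e}{v_j(y_+)}\geq-h(y_+)-\frac Cs\geq\frac{\rho(x)^{-4}}{C},
\]
and so $v_j(x)\leq v_j(y_+)+s/2\leq\rho(x)^3$ for small $\rho_0$.

Suppose that $d(x)\geq r-3\delta$. In the same way $v_j(y_-)/j\geq h(y_-)-C/s\geq1$. Hence $u_j(x)\geq j$, and $u(x)=\infty$.

It follows that $\{u\leq T\}$ is a closed subset of $\{f\leq T\}\cap\{d\leq r-3\delta\}$. By (a), $u$ is proper on $\Omega$.
\end{proof}

Let $\hat g$ be the metric \eqref{Eq: metric} on $\Omega$ associated with $Z[u]$. We now show that it is very close to $g$ near $K$.

\begin{prop}[Smallness near $K$]\label{Prop: small}
On $M\cap\{d\leq\delta\}$ we have $p\leq1$ and
\[
|\nabla^k(\hat g-g)|\leq C\rho^4\quad\text{for }k=0,1,2.
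\]
\end{prop}

\begin{proof}
We first claim that $p\leq\frac34$ on $\{d\leq2\delta\}$. Suppose that $p(x)>\frac34$ at such a point, and write $\rho$ for $\rho(x)$. Let $\zeta=1-\rho^{-2}\dist(x,\cdot)^2$ on $B(x,\rho)$. At a maximum point of $p\zeta^2$ we have $p\geq p\zeta^2>\frac34$, and therefore $(p-\frac12)\zeta^2\geq\frac14$. By \eqref{Eq: PDE} and Lemma \ref{Lem: gradient} with $\vp=-2\log\zeta$ and $\psi=0$,
\[
\frac{\e}{v^2}\Big(p-\frac12\Big)-|\nabla h|\leq\frac{C}{\rho^2\zeta^2}.
\]
On this ball $v\leq C\rho^3$, and $|\nabla h|\leq C\rho^{-5}$ by (d). Multiplying by $\zeta^2$ gives $\rho^{-6}\leq C\rho^{-5}$, which is false for small $\rho_0$. The claim follows.

On $\{d\leq2\delta\}$ we thus have $Z=\lambda\nabla u$ and $\Div(\lambda\nabla u)=F:=-h-\e/v$. From (b), (d) and $v\geq c_0\rho^4$ we obtain
\[
|F|\leq C\rho^{-4},\qquad|\nabla F|\leq C\rho^{-8},\qquad|\nabla^2F|\leq C\rho^{-12}+C\rho^{-8}|\nabla^2u|.
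\]
Differentiating the equation shows that $\omega=du$ solves the linear system
\[
\Delta\omega+\nabla_{\nabla\log\lambda}\,\omega+(\nabla^2\log\lambda-\Ric)(\omega)=d(F/\lambda),\qquad|\omega|\leq1.
\]
Fix $x$ with $d(x)\leq\delta$. Write $\rho$ for $\rho(x)$ and put $s=\lambda(x)^{1/2}=\rho^{10}$. After rescaling $B(x,s)$ to unit size, the coefficients of this system are bounded in $C^1$ by (b). Since $s^2|d(F/\lambda)|\leq C\rho^{-8}$, interior $L^q$ estimates give $s|\nabla^2u|\leq C\rho^{-8}$ on $B(x,s/2)$. Consequently $s^3|\nabla d(F/\lambda)|\leq C\rho^{-16}$ there, and Schauder estimates give $s^2|\nabla^3u|(x)\leq C\rho^{-16}$. Therefore at $x$,
\[
|Z|\leq s^2,\qquad|\nabla Z|\leq C\rho^{-8}s,\qquad|\nabla^2Z|\leq C\rho^{-16}.
\]
So $Z\otimes Z$ and its first two derivatives are bounded by $C\rho^{-16}s^2=C\rho^4$. By \eqref{Eq: metric}, $\hat g-g$ is a smooth function of $Z\otimes Z$ which vanishes at zero. This completes the proof.
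\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{intro-main}]
We estimate $R(\hat g)$ by Proposition \ref{Prop: deformation}, with $F=-h-\e/v$. Since $|\nabla f|\leq\frac12$,
\[
czF^2+2\langle Z,\nabla F\rangle\geq z\left(cF^2+\frac{\e(2p-1)}{v^2}-2|\nabla h|\right).
\]
Suppose first that $p\geq1$. The Cauchy-Schwarz inequality gives
\[
h^2=\Big(F+\frac\e v\Big)^2\leq\Big(\frac1c+\e\Big)\Big(cF^2+\frac\e{v^2}\Big).
\]
By \eqref{Eq: constants} and the shielding inequality (c), the right side of the preceding estimate is at least $z(c'h^2-2|\nabla h|)\geq-\kappa$. If $p<1$, then $z\leq\rho^{20}$, while $v^{-2}+|\nabla h|\leq C\rho^{-8}$. In this case it is at least $-C\rho^{12}$. Altogether, for small $\rho_0$,
\[
\Theta^{\frac2{n-1}}R(\hat g)\geq\sigma-\kappa-C\rho_0>\sigma_-\geq0.
\]
Since $\Theta\leq1$, we conclude that $R(\hat g)\geq\sigma-\kappa-C\rho_0$ on $\Omega$.

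Define
\[
g'=\zeta_0g+(1-\zeta_0)\hat g.
\]
Then $g'=g$ on $\{d\leq\delta/2\}$ and $g'=\hat g$ on $\{d\geq\delta\}$. On $\{d\leq\delta\}$, Proposition \ref{Prop: small} and (b) give $|\nabla^k(g'-g)|\leq C\rho^3$ for $k\leq2$. As $|\Rm|\leq\rho^{-1}$, we have $R(g')\geq\sigma-C\rho^2$ there. Hence $\inf_\Omega R(g')>\sigma_-$.

Finally, $|du|_{g'}\leq C$ by Propositions \ref{Prop: deformation} and \ref{Prop: small}, and $u$ is proper on $\Omega$. So $g'$ is complete. Taking the union over all components $M$ finishes the proof.
\end{proof}

\begin{rem}
The hypothesis $\sigma_-\geq0$ was used only when we divided by $\Theta^{2/(n-1)}$. We do not treat negative lower bounds here.
\end{rem}

\section{Sharpness and applications}

\subsection{Proof of Theorem \ref{intro-sharp}}
The example is Gromov's extremal torical band \cite{Gromov2018} with one end capped off. On $X=\mathbb R^2\times\mathbb T^{n-2}$ consider
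\[
g=dt^2+\sum_{i=1}^{n-1}\phi_i(t)^2d\theta_i^2,\qquad0\leq t<t_*,
\]
where $(t,\theta_1)$ are polar coordinates on an open disk, identified with $\mathbb R^2$. With $k_i=\phi_i'/\phi_i$ and $H=\sum k_i$, we have
\[
R(g)=-2H'-H^2-\sum k_i^2.
\]
Fix a small $\eta>0$. For $t\leq\eta$ let $g$ be the product of a flat torus with a cap in the round two-sphere of scalar curvature $\sigma$. There $k_1=H=H_0(t):=\sqrt{\sigma/2}\cot(\sqrt{\sigma/2}\,t)$, and the other $k_i$ vanish.

Let $\beta:\mathbb R\to[0,1]$ be smooth, with $\beta=1$ for $t\leq\eta$ and $\beta=0$ for $t\geq2\eta$. We continue the metric by setting
\[
k_1=\frac{1+(n-2)\beta}{n-1}H,\qquad k_2=\dots=k_{n-1}=\frac{1-\beta}{n-1}H,
\]
and solving the ordinary differential equation $R(g)=\sigma$ for $H$ up to its blow-up time $t_*$. Since $\sum k_i^2\leq H^2$, comparison gives $H(2\eta)\geq H_0(2\eta)$, which tends to infinity as $\eta\to0$. For $t\geq2\eta$ the equation is $-2H'=\sigma+cH^2$. Hence
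\[
t_*=2\eta+\frac2{\sqrt{c\sigma}}\left(\frac\pi2+\arctan\Big(\sqrt{c/\sigma}\,H(2\eta)\Big)\right)\longrightarrow\frac{2\pi}{\sqrt{c\sigma}}.
\]
For small $\eta$ we have $t_*>r$, so the torus $K=\{t=0\}$ lies in $X_{-r}$.

Suppose that an open set $\Omega\supset K$ has a complete metric with scalar curvature at least $\sigma_->0$. We may assume that $\Omega$ is connected. It is non-compact, since $X$ is connected and non-compact. Choose $t_1>0$ with $V=\{t\leq t_1\}\subset\Omega$, and a large connected compact smooth domain $W\subset\Omega$ containing $V$ in its interior. Then $Y=\overline{W\setminus V}$ is a compact spin band between $\partial V$ and $\partial W\neq\emptyset$. The map $(\theta_1,\dots,\theta_{n-1}):Y\to\mathbb T^{n-1}$ has degree one on $\partial V$.

By the width inequality for overtorical bands (see \cite{Gromov2018}, and \cite{Zeidler} for spin bands of any dimension), the distance between $\partial V$ and $\partial W$ is at most $C(n)/\sqrt{\sigma_-}$. By completeness this distance can be made arbitrarily large, which is a contradiction. \qed

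\subsection{Two applications}
Gromov's compactness question asks whether a manifold satisfying the hypothesis of the next corollary has a complete metric of uniformly positive scalar curvature. Weinberger-Xie-Yu \cite{WXY} showed that in general it does not. The answer becomes positive on an exhaustion by open sets.

\begin{cor}
Let $n\geq3$. Suppose that for every compact $V\subset X^n$ and every $r>0$ there is a metric on $X$ with $R\geq1$ for which the closed $r$-neighborhood of $V$ is compact. Then every compact subset of $X$ lies in a relatively compact open set which carries a complete metric with $R\geq1$.
\end{cor}

\begin{proof}
Apply Theorem \ref{intro-main} with $K=V$, $\sigma=1$ and $\sigma_-=\frac12$, and rescale.
\end{proof}

Theorem \ref{intro-main} also localizes estimates that are known for complete manifolds. As an example we use the main theorem of the preprint \cite{OA2}. It states that a complete connected $n$-manifold with $n\geq4$ and $R\geq1$ admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most a constant $D_n$.

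\begin{cor}
For $n\geq4$ there is a constant $r_n$ with the following property. If $(X^n,g)$ is any Riemannian manifold with $R(g)\geq2$, then $X_{-r_n}$ admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $D_n$ in $X$.
\end{cor}

\begin{proof}
Apply Theorem \ref{intro-main} with $\sigma=2$, $\sigma_-=1$, $r=2\pi$ and $K=X_{-r}$. Then apply \cite{OA2} to each component of $(\Omega,g')$, and restrict the resulting map to $X_{-r_n}$, where $r_n=r+2D_n$. For $x\in X_{-r_n}$ the ball $B(x,2D_n)$ lies in $K$, where $g'=g$. So every point at $g'$-distance at most $D_n$ from $x$ is also at $g$-distance at most $D_n$ from $x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} C. B\"ar and B. Hanke, {\it Boundary conditions for scalar curvature}, in Perspectives in Scalar Curvature, Vol. 2, World Scientific, 2023.

\bibitem{Bartnik} R. Bartnik, {\it Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. 37 (1993).

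\bibitem{BZ} Y. Bi and J. Zhu, {\it Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BK} H. Bray and M. Khuri, {\it P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. 15 (2011).

\bibitem{BW} S. Brendle and Y. Wang, {\it A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{Chen} S. Chen, {\it Uniformly positive scalar curvature on manifold interiors}, arXiv:2610.07608.

\bibitem{CLZ} J. Chu, M.-C. Lee and J. Zhu, {\it Singular positive mass theorem with arbitrary ends}, arXiv preprint, 2022.

\bibitem{CF} P. Concus and R. Finn, {\it On capillary free surfaces in a gravitational field}, Acta Math. 132 (1974).

\bibitem{GT} D. Gilbarg and N. Trudinger, {\it Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GW} R. Greene and H. Wu, {\it $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

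\bibitem{Gromov2017} M. Gromov, {\it 101 questions and problems around scalar curvature}, manuscript, 2017.

\bibitem{Gromov2018} M. Gromov, {\it Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018).

\bibitem{Gromov2023} M. Gromov, {\it Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

\bibitem{Korevaar} N. Korevaar, {\it An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45 (1986).

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, {\it The positive mass theorem with arbitrary ends}, J. Differential Geom. 128 (2024).

\bibitem{Miao} P. Miao, {\it Nonexistence of NNSC fill-ins with large mean curvature}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{OA1} OpenAI, {\it Positive scalar curvature forces rational inessentiality}, preprint, 2026, github.com/openai/math.

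\bibitem{OA2} OpenAI, {\it Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem{PV} S. Pigola and G. Veronelli, {\it The smooth Riemannian extension problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).

\bibitem{SY} R. Schoen and S.-T. Yau, {\it Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem{SWW} Y. Shi, W. Wang and G. Wei, {\it Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. 784 (2022).

\bibitem{WangZhang} G. Wang and Y. Zhang, {\it Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\bibitem{WWZ} W. Wang and J. Zhu, {\it The metric extension problem under positive and negative curvature conditions}, arXiv:2609.21518.

\bibitem{WZ} Z. Wang and J. Zhu, {\it Quadratic scalar curvature decay and uniform positivity in dimensions four through seven}, arXiv:2609.03676.

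\bibitem{WXY} S. Weinberger, Z. Xie and G. Yu, {\it On Gromov's compactness question regarding positive scalar curvature}, arXiv:2112.13897.

\bibitem{Zeidler} R. Zeidler, {\it Band width estimates via the Dirac operator}, J. Differential Geom. 122 (2022).

\end{thebibliography}

\end{document}
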